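\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,textwidth=15cm,textheight=24cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem*{dfn*}{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bo}{\partial}
\newcommand{\inc}{\subset}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\calb}{\mathcal B}
\newcommand{\cald}{\mathcal D}
\newcommand{\calh}{\mathcal H}
\newcommand{\calu}{\mathcal U}

\begin{document}

\title{JSJ decompositions over surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the flexible vertices of JSJ decompositions over surface groups. These edge groups are in general neither slender nor small.

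Let $G$ be torsion-free and finitely presented, with $H^i(G;\mathbb F_2G)=0$ for $i\le2$; for instance, $G$ may be one-ended and simply connected at infinity. We prove that every flexible vertex group is the fundamental group of a compact aspherical $3$-manifold, attached to the rest of $G$ along its incompressible boundary. This is the analogue, one dimension higher, of the theorem of Rips and Sela on cyclic splittings. It gives a criterion for recognizing $3$-manifold groups which assumes neither Poincar\'e duality nor any form of negative curvature.
\end{abstract}

\section*{Introduction}

\subsection*{Crossing splittings}

Say that two splittings of a group \emph{cross} if an edge group of one of them fixes no point in the Bass--Serre tree of the other. Rips and Sela \cite{RS} found that crossing has a topological cause: in a one-ended finitely presented group, cyclic splittings which cross come from intersecting curves on a surface or a $2$-orbifold. Dunwoody--Sageev \cite{DS} and Fujiwara--Papasoglu \cite{FP} extended this to slender edge groups. The cause is again a $2$-orbifold, now with a fiber.

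Guirardel and Levitt \cite{GL} put these results in the following form. Fix a family of allowed edge groups. A subgroup is \emph{universally elliptic} if it fixes a point in every allowed tree. A \emph{JSJ tree} has universally elliptic edge stabilizers, and maps equivariantly to every other allowed tree with this property. Its vertex stabilizers which are not universally elliptic are \emph{flexible}; all crossing takes place inside them. A finitely presented group has a JSJ tree over any family \cite[Theorem 2.16]{GL}. The whole difficulty is therefore to say what the flexible vertices are.

The general answers given in \cite{GL} concern edge groups which do not act irreducibly on the trees considered, and the surfaces are assembled from lines invariant under these groups. Guirardel and Levitt ask what happens for arbitrary small edge groups. We do not treat that class. We leave small groups altogether, and show that the phenomenon found by Rips and Sela occurs again in the next dimension.

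\subsection*{Hanging $3$-manifolds}

By a \emph{surface group} we mean the fundamental group of an aspherical surface, not necessarily compact or orientable. It is either free or a \emph{closed surface group}, and its subgroups are again surface groups.

\begin{dfn*}
A vertex stabilizer $Q$ of a tree is a \emph{hanging $3$-manifold group} if $Q=\pi_1(M)$, where:
\begin{itemize}
\item $M$ is a compact aspherical $3$-manifold with $\pi_1$-injective (possibly empty) boundary;
\item every incident edge stabilizer has finite index in a boundary subgroup, and every boundary subgroup contains an incident edge stabilizer.
\end{itemize}
\end{dfn*}

Let $k$ be the field with two elements. One-endedness is the vanishing of $H^i(G;kG)$ for $i\le1$, and we need one more degree. Borrowing a term from \cite{Mg}, we say that $G$ is \emph{$1$-acyclic at infinity} if
$$H^i(G;kG)=0\qquad\text{for } i\le 2 .$$
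This holds for one-ended groups which are simply connected at infinity, and for duality groups of dimension at least $3$.

\begin{thmi}[Theorem \ref{main}]\label{A}
Let $G$ be torsion-free, finitely presented, and $1$-acyclic at infinity. Every flexible vertex stabilizer of a JSJ tree of $G$ over surface groups is a hanging $3$-manifold group.
\end{thmi}

The splittings of such a vertex group come from closed incompressible surfaces in $M$ (Corollary \ref{dual}). Thus splittings over surface groups cross only because surfaces intersect in a $3$-manifold. The assumption on $H^2(G;kG)$ cannot be dropped (Example \ref{FF}).

Nothing three-dimensional is assumed about $G$, which may have infinite cohomological dimension. The conclusion is an actual manifold, and not only a Poincar\'e duality pair. When the JSJ tree is a point we obtain a recognition theorem.

\begin{cori}[Corollary \ref{recog}]\label{B}
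Let $G$ be as in Theorem \ref{A}. Suppose that $G$ has two splittings over surface groups such that every subgroup elliptic in both is free. Then $G$ is the fundamental group of a closed aspherical $3$-manifold.
\end{cori}

Every closed hyperbolic $3$-manifold has a finite cover whose group has two such splittings (Example \ref{fib}).

\subsection*{Earlier work}

For splittings over $\Z^2$, Seifert fibered vertex groups already occur in \cite{DS,FP}. For other closed surface groups, the closest work we know is that of Margolis \cite{Mg}. Under an acyclicity assumption like ours, he proves quasi-isometry invariance of certain splittings over Poincar\'e duality groups, using a $3$-separation hypothesis which excludes crossing. Haulmark and Manning \cite{HM} obtain splittings over virtual surface groups from separating circles in a boundary, again when these do not cross. Markovic \cite{Mk} recognizes $3$-manifold groups from their surface subgroups, among hyperbolic groups whose boundary is known to be a sphere.

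Several of our tools come from elsewhere. A separating Poincar\'e duality subgroup defines a class in $H^*(G;kG)$, and the idea of studying the elements which preserve such a class is due to Kleiner; see \cite{Mg}, and \cite{KR} for earlier cohomological methods. Lemma \ref{cycles} is a local form of the coarse Alexander duality of Kapovich and Kleiner \cite{KK}. Mihalik and Shepherd \cite{MS} improve a splitting by cutting up its half-spaces, as we do in Lemma \ref{circuit}. Whitehead graphs are used in the manner of \cite{St,CM}. Section \ref{mfd} contains a loop theorem based on Maskit's planarity theorem \cite{Ms}; for Poincar\'e duality pairs see Crisp \cite{Cr}. Studying a flexible vertex through a tree which is maximal for domination is an idea of \cite[Section 6]{GL}.

\subsection*{Contents of the paper}

$\bullet$ Section \ref{prel} collects facts about trees, and shows that $G$ does not split over a free group.

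$\bullet$ In Section \ref{class} we attach to each edge a non-zero class in $H^3(G;kG)$. One should think of it as the class of a point in a $3$-manifold which has not yet been constructed. Edges which cross have the same class.

$\bullet$ Section \ref{surf} contains the main step. The intersection of two crossing edge groups need not be cyclic, or even finitely generated, so there are no obvious curves along which to glue the two surfaces. We use the common class to find, in a vertex group adjacent to a crossed edge, a splitting along a compact surface whose boundary consists of disjoint simple curves on the incident closed surfaces.

$\bullet$ In Section \ref{mfd} we thicken these surfaces to a $3$-manifold and compress its boundary. If the tree is maximal, the result carries the whole vertex group.

$\bullet$ In Section \ref{flex} we glue these manifolds together and prove the results stated above.

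\section{Preliminaries}\label{prel}

Throughout, $G$ is torsion-free, finitely presented, and $1$-acyclic at infinity. All coefficients are vector spaces over $k$, so there are no signs. We identify a set of cells with its characteristic cochain.

\subsection{Trees}

Actions on trees are simplicial and without inversion. Actions of $G$ are assumed to be minimal; actions of its subgroups are not. A tree \emph{dominates} another if it maps to it equivariantly. A \emph{surface tree} is a $G$-tree whose edge stabilizers are surface groups. We use the following facts.

\begin{itemize}
\item[(T1)] Suppose that the edge stabilizers of $T_1$ are elliptic in $T_2$. Replacing each vertex $v$ of $T_1$ by the minimal subtree of $G_v$ in $T_2$ (a point if $G_v$ is elliptic) gives a refinement of $T_1$. Its elliptic subgroups are those elliptic in both $T_1$ and $T_2$, and it is a surface tree if they are \cite[Proposition 2.2, Remark 2.4]{GL}.
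\item[(T2)] A splitting of $G_v$ in which the incident edge groups are elliptic may be used to refine the tree at $v$ \cite[Lemma 4.12]{GL}.
\item[(T3)] If $T_1,T_2,\dots$ are surface trees, each refining the previous one, then some surface tree dominates all of them. This is a form of Dunwoody's accessibility \cite[Proposition 2.17]{GL}.
\item[(T4)] Two subsets of a set $\Omega$ are \emph{nested} if one of them or its complement is disjoint from the other or its complement. Let $\calh$ be a family of pairwise nested, non-empty, proper subsets, closed under complementation. Suppose that any two points are separated by finitely many members. Then there are a tree and a map from $\Omega$ to its vertex set, such that taking preimages is a bijection from half-trees to $\calh$. The construction is equivariant \cite[Section II.1]{DD}.
\end{itemize}

\subsection{Free subgroups}

Let $(X,\bo X)$ be a CW pair, with $X$ connected, of finite $2$-skeleton and fundamental group $P$. A cochain with coefficients in $kP$ is a cochain on $\wt X$ whose support meets each $P$-orbit of cells in a finite set. In degrees at most $2$ this means finite support. The group $P$ acts on $H^*(X,\bo X;kP)$ by translation.

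For $i\le2$, the functor $H^i(X,\bo X;-)$ commutes with direct sums. Indeed cochains do so in degrees at most $2$, and $\bigoplus_j C^3(N_j)\to C^3(\bigoplus_j N_j)$ is injective.

\begin{lem}\label{free}
Suppose that $H^i(X,\bo X;kP)=0$ for $i=1,2$. If $K<P$ is free, then $H^1(X,\bo X;kP\otimes_KN)=0$ for every $kK$-module $N$.
\end{lem}

\begin{proof}
The ring $kK$ has global dimension at most $1$. So there is an exact sequence $0\to N_1\to N_0\to kP\otimes_KN\to0$ with $N_0,N_1$ projective over $kP$. Both $H^1(X,\bo X;N_0)$ and $H^2(X,\bo X;N_1)$ vanish, since cohomology commutes with direct sums in these degrees.
\end{proof}

Let $e$ be an edge of a $G$-tree, and $x$ a vertex. Sending $g$ to the set of edges of the orbit $Ge$ in $[x,gx]$ defines a cocycle. We denote its class by
$$u_e\in H^1(G;k[G/G_e]).$$
The values of a coboundary have supports of bounded size. Hence $u_e$ has non-zero restriction to $\langle g\rangle$ whenever $e$ lies on the axis of a hyperbolic element $g$. By minimality $u_e\ne0$, so $G_e$ is not free by Lemma \ref{free}. Subgroups of infinite index in surface groups are free, and we get:

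\begin{cor}\label{closed}
Edge stabilizers of surface trees are closed surface groups. Any inclusion between two of them has finite index.\qed
\end{cor}

In particular, edge stabilizers of surface trees are finitely presented. So are their vertex stabilizers, because $G$ is.

\subsection{Maximal trees}

A surface tree is \emph{maximal} if it dominates every surface tree which dominates it. The following argument is that of \cite[Lemma 6.12]{GL}.

\begin{lem}\label{max}
Every surface tree is dominated by a maximal one.
\end{lem}

\begin{proof}
There are countably many surface trees, because all stabilizers are finitely generated. By Zorn's lemma it suffices to dominate a sequence in which $T_{n+1}$ dominates $T_n$. Each edge stabilizer of $T_n$ contains one of $T_{n+1}$. The index is finite, so it is elliptic in $T_{n+1}$. By (T1) we may assume inductively that $T_{n+1}$ refines $T_n$, and (T3) applies.
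\end{proof}

\section{The class of an edge}\label{class}

\subsection{Definition}

Let $e$ be an edge of a surface tree, and $H=G_e$. For a $kH$-module $N$, induction maps $H^i(H;N)$ to $\mathrm{Ext}^i_{kG}(k[G/H],kG\otimes_HN)$. Taking the Yoneda product with $u_e$ gives a map
$$\bo_e:H^i(H;N)\to H^{i+1}(G;kG\otimes_HN).$$
It is natural in $N$ and commutes with connecting homomorphisms, since induction is exact. If $N$ is a $kG$-module, then $kG\otimes_HN=k[G/H]\otimes N$, and
\begin{equation}\label{proj}
\bo_e(y_{|H})=u_e\cup y\qquad\text{for } y\in H^i(G;N).
\end{equation}
Recall that $H^i(H;kH)$ is the compactly supported cohomology of a plane. It is $k$ for $i=2$, and $0$ otherwise.

\begin{dfn}[Class of an edge]
The class $c_e\in H^3(G;kG)$ is the image under $\bo_e$ of the generator of $H^2(H;kH)$.
\end{dfn}

By naturality $gc_e=c_{ge}$. In particular $G_e$ fixes $c_e$.

\begin{lem}\label{nonzero}
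The class $c_e$ is non-zero.
\end{lem}

\begin{proof}
A cell structure on the surface with one vertex and one face gives exact sequences
$$0\to I\to kH\to k\to0,\qquad 0\to kH\to (kH)^m\to I\to0 .$$
Their connecting maps $H^0(H;k)\to H^1(H;I)\to H^2(H;kH)$ are injective, so send $1$ to the generator. Hence $c_e$ is the image of $\bo_e(1)=u_e$ under
$$H^1(G;k[G/H])\to H^2(G;kG\otimes_HI)\to H^3(G;kG).$$
These two maps are injective because $H^1(G;kG)=H^2(G;kG)=0$.
\end{proof}

\subsection{Crossing edges}

\begin{lem}\label{cross}
Let $b$ and $e$ be edges of surface trees $U$ and $T$. Suppose that $e$ lies on the axis of a hyperbolic element of $G_b$. Then $c_b=c_e$, and $G_e$ is not elliptic in $U$.
\end{lem}

\begin{proof}
The group $K=G_b\cap G_e$ has infinite index in $G_b$, so is free. A basis of $K$, indexed by a set $J$, gives an exact sequence
\begin{equation}\label{res}
0\to\bigoplus_{j\in J}kK\to kK\to k\to0 .
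\end{equation}
The orbit of $(b,e)$ spans a summand $k[G/K]$ of $k[G/G_b]\otimes k[G/G_e]$. Let $w\in H^2(G;k[G/K])$ be the corresponding component of $u_b\cup u_e$. By \eqref{proj} and commutativity of the cup product,
$$w=\bo_b(y)=\bo_e(y').$$
Here $y\in H^1(G_b;k[G_b/K])$ is the component of $u_{e|G_b}$ given by the orbit $G_be$, and $y'$ is the analogous component of $u_{b|G_e}$. The class $y$ is non-zero, since its cocycle is unbounded on the powers of the given hyperbolic element.

Induce \eqref{res} to $G_b$. The connecting map sends $y$ to an element $(y_j)$ of $\bigoplus_JH^2(G_b;kG_b)=\bigoplus_Jk$, which is non-zero because $H^1(G_b;kG_b)=0$. Define $(y'_j)$ in the same way. Now induce \eqref{res} to $G$, apply the connecting map to $w$, and project the coefficients to the $j$-th summand. We get
$$y_j\,c_b=y'_j\,c_e\qquad\text{in } H^3(G;kG).$$
Take $j$ with $y_j=1$. As $c_b\ne0$, we have $y'_j=1$ and $c_b=c_e$. Moreover $u_{b|G_e}\neq0$, so $G_e$ fixes no vertex of $U$.
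\end{proof}

\subsection{Vertex groups}\label{pair}

Let $v$ be a vertex of a non-trivial surface tree $U$. Write $P=G_v$, and let $\calb$ be the set of edges at $v$. Choose a $K(P,1)$ complex $X$ with finite $2$-skeleton, containing a closed surface $\bo X$ whose components represent the incident edge groups, one for each orbit in $\calb$. The preimage $\bo\wt X$ of $\bo X$ in $\wt X$ is a disjoint union of planes $\Pi_b$, $b\in\calb$, with $\Pi_b$ stabilized by $G_b$.

Thus $H^i(\bo X;kP)$ vanishes for $i\le1$, and equals $k[\calb]$ for $i=2$. Let $\bar c_b\in H^3(X,\bo X;kP)$ be the image of $b$ under the connecting map.

\begin{prop}\label{vertex}
The group $P$ is one-ended, and $H^i(X,\bo X;kP)=0$ for $i\le2$. Each $\bar c_b$ is non-zero, and $\bar c_b=\bar c_{b'}$ if and only if $c_b=c_{b'}$.
\end{prop}

\begin{proof}
Consider the Mayer--Vietoris sequence of $U$ with coefficients in $kG$. In degrees at most $2$, its vertex and edge terms are direct sums over all vertices and edges of $U$. It shows that $H^1(G_w;kG_w)=0$ for every vertex $w$, and gives an exact sequence
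$$0\to\bigoplus_{w}H^2(G_w;kG_w)\xrightarrow{\ \rho\ }k[E(U)]\to H^3(G;kG).$$
The last map sends $b$ to $c_b$. The map $\rho$ is restriction, and sends the summand of $w$ into the span of the edges at $w$. So $H^2(X;kP)\to H^2(\bo X;kP)$ is injective, and the exact sequence of the pair gives the first assertion.

For the second, it suffices to show that any $a\in k[\calb]$ with trivial image in $H^3(G;kG)$ comes from $H^2(P;kP)$. Write $a=\sum_w\rho(a_w)$. If $a_w\ne0$ for some $w\ne v$, choose such a $w$ as far from $v$ as possible. Then $\rho(a_w)$ can only involve the edge $b$ at $w$ which points towards $v$. So $\rho(a_w)=b$ and $c_b=0$, contradicting Lemma \ref{nonzero}.
\end{proof}

\section{A surface with boundary}\label{surf}

We keep the notation of Subsection \ref{pair}, and assume that $G_{b_0}$ is not universally elliptic for some $b_0\in\calb$. We shall split the pair $(X,\bo X)$ along a compact surface.

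\subsection{Lines}

Choose a surface tree $T$ with an edge $e_0$ on the axis of an element of $G_{b_0}$. Let $R_0$ be the $P$-tree obtained from $T$ by collapsing all edges outside $Pe_0$, and orient its edges invariantly. Write $C_0=P\cap G_{e_0}$ and $c=\bar c_{b_0}$.

By Lemma \ref{cross}, $G_{e_0}$ is not elliptic in $U$. So $C_0$ has infinite index in it, and is free. The same lemma gives $c_{b_0}=c_{e_0}$, so $C_0$ fixes $c$ by Proposition \ref{vertex}.

Choose an equivariant map $\bo\wt X\to R_0$ transverse to the midpoints of edges. Their preimage is a family of disjoint co-oriented curves, each lying \emph{over} an edge. We choose the map so that the number of orbits of curves is minimal. This has two consequences.

\begin{itemize}
\item[(a)] \emph{If $\Pi_b$ contains a curve over $e_0$, then $\bar c_b=c$.} Indeed $e_0$ lies on the axis of an element of $G_b$. Otherwise, projecting to the minimal subtree of $G_b$, or to a fixed point, would remove this curve. Lemma \ref{cross} and Proposition \ref{vertex} apply.

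\item[(b)] \emph{No plane $\Pi_b$ contains a region $\Theta$ with the following properties: its boundary is a non-empty union of curves over a single edge $e$, it lies on the same side of all these curves, and its $G_b$-translates are disjoint or equal.} Otherwise we could send a neighborhood of $\Theta$ to the opposite endpoint of $e$, equivariantly, and remove its boundary curves.
\end{itemize}

By (b) no curve is a circle. So all curves are \emph{lines}, with infinite cyclic stabilizer. The image of $\Pi_{b_0}$ contains an axis through $e_0$, and we fix a line $\ell_0\inc\Pi_{b_0}$ over $e_0$.

Triangulate $\bo X$ so that the lines are the cores of disjoint \emph{strips}, which are subcomplexes without interior vertices. We may take the $2$-skeleton of $X$ to be simplicial, with $\bo X$ a subcomplex. Let $Y$ be the $2$-skeleton of $\wt X$. The \emph{sides} of a line $\ell$ are the two boundary components of its strip, and $\ell^*$ is the set of edges crossing $\ell$.

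\begin{prop}\label{essential}
There is a set $z$ of lines containing $\ell_0$, whose $P$-translates are disjoint or equal, with the following properties.
\begin{enumerate}
\item The stabilizer $C$ of $z$ is the fundamental group of a compact surface $F$, and $z$ is in $C$-equivariant bijection with the set of boundary components of $\wt F$.
\item The translates $gz$ are the edges of a $P$-tree $R$ with no global fixed point. There is an equivariant map $\bo\wt X\to R$ which sends the strips of the lines of $gz$ across the edge $gz$, and the rest of $\bo\wt X$ to vertices.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Cuts and cycles}

Let $\Omega$ be the vertex set of $\bo\wt X$, with the metric induced by the $1$-skeleton of $Y$. It is coarsely dense in $Y$. For $D\inc\Omega$, write $D^c=\Omega\setminus D$. The \emph{$r$-frontier} of $D$ is the set of points of $\Omega$ within distance $r$ of both $D$ and $D^c$.

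\begin{dfn}[Cut, trace]
Let $K<P$, and let $z$ be a set of lines. A set $D\inc\Omega$ is a \emph{$K$-cut with trace $z$} if its coboundary in $\bo\wt X$ is $\sum_{\ell\in z}\ell^*$, and each of its $r$-frontiers lies in finitely many $K$-orbits.
\end{dfn}

The $K$-cuts form a Boolean algebra, and taking traces respects symmetric differences. We extend a cut to all vertices of $Y$ using a nearest point projection to $\Omega$. Its coboundary $\delta D$ in $Y$ then lies in finitely many $K$-orbits of edges.

\begin{lem}\label{empty}
If $K$ is free, the only $K$-cuts with empty trace are $\emptyset$ and $\Omega$. So a $K$-cut is determined by its trace, up to complementation.
\end{lem}

\begin{proof}
The functions $P\to k$ supported on finitely many cosets $Kg$ form a module induced from $K$. If $D$ has empty trace, $\delta D$ is a relative cocycle with coefficients in this module. By Lemma \ref{free}, $\delta D=\delta\varphi$ with $\varphi$ vanishing on $\Omega$. So $D$ is constant on $\Omega$.
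\end{proof}

Call a pair $(C,\Lambda)$ \emph{admissible} if $C<C_0$ is finitely generated, $\Lambda$ is a non-empty finite union of $C$-orbits of lines over $e_0$, and $C$ contains the stabilizer of each line of $\Lambda$. Let $\Gamma$ be a Cayley tree of the free group $C$. For $\ell\in\Lambda$, let $\alpha(\ell)\inc\Gamma$ be the axis of its stabilizer. Each edge of $\Gamma$ lies on $\alpha(\ell)$ for finitely many $\ell$. A subset $z\inc\Lambda$ is a \emph{cycle} if each edge lies on $\alpha(\ell)$ for an even number of $\ell\in z$.

\begin{lem}\label{cycles}
A subset of $\Lambda$ is the trace of a $C$-cut if and only if it is a cycle. There is a constant $r_1$ such that the $r$-frontier of any $C$-cut with trace $z\inc\Lambda$ lies within distance $r+r_1$ of the lines of $z$.
\end{lem}

\begin{proof}
Let $C^*_0$ be the relative cochain complex of $(X,\bo X)$ with coefficients in $kP$. The group $C$ acts freely on $\Gamma$ and fixes $c$. So we may choose, $C$-equivariantly, a cocycle $\gamma_x\in C^3_0$ representing $c$ for each vertex $x$ of $\Gamma$, and a cochain $\eta_a\in C^2_0$ with $\delta\eta_a=\gamma_x+\gamma_y$ for each edge $a=xy$.

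Fix $\ell\in\Lambda$, with stabilizer $\langle g\rangle$. Choose a triangle $\sigma$ in its strip and a vertex $x\in\alpha(\ell)$. Let $\varepsilon$ be the set of edges crossed by $\ell$ between $\sigma$ and $g\sigma$. Then
$$\delta\varepsilon=\sigma+g\sigma+\mu,\qquad\text{with }\mu\in C^2_0 .$$
Let $\eta$ be the sum of the $\eta_a$ along $[x,gx]$. By (a), the cocycle $\delta\sigma$ represents $c$, so $\delta\sigma+\gamma_x=\delta\kappa$ for some $\kappa\in C^2_0$. It follows that $\mu+\eta+\kappa+g\kappa$ is a cocycle in $C^2_0$. By Proposition \ref{vertex} it equals $\delta\lambda$, with $\lambda\in C^1_0$. All these cochains of degree at most $2$ have finite support. We may therefore define
$$\beta_\ell=\sum_{n\in\Z}g^n(\varepsilon+\lambda),\qquad\text{and we get}\qquad \delta\beta_\ell=\sum_{a\inc\alpha(\ell)}\eta_a .$$
The cochain $\beta_\ell$ restricts to $\ell^*$ on $\bo\wt X$, is $\langle g\rangle$-invariant, and is supported at bounded distance from $\ell$. We do this for one line in each $C$-orbit, and extend equivariantly.

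If $z$ is a cycle, the locally finite sum $\beta_z=\sum_{\ell\in z}\beta_\ell$ is a cocycle on $Y$. So it is the coboundary of a set of vertices. The intersection of this set with $\Omega$ is a $C$-cut with trace $z$, and its frontiers satisfy the required bound. By Lemma \ref{empty}, the only other $C$-cut with trace $z$ is its complement.

Conversely, let $D$ be a $C$-cut with trace $z\inc\Lambda$, and let $a$ be an edge of $\Gamma$. Map the vertices of $Y$ to vertices of $\Gamma$, $C$-equivariantly, and let $J$ be the preimage of one side of $a$. Then $\delta J$ meets each $C$-orbit of edges in a finite set. So the simplicial cup product
$$\omega=\delta D\cup\delta J=\delta(D\cup\delta J)$$
is a $2$-cocycle on $\wt X$ with finite support. On $\bo\wt X$ it is supported in the strips of the lines of $z$. By Stokes' formula, its sum over the strip of $\ell$ is the sum of $\delta J$ along one side of $\ell$. This is $1$ exactly when $a\inc\alpha(\ell)$.

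Let $n$ be the number of $\ell\in z$ with $a\inc\alpha(\ell)$. By (a), the composite
$$H^2(X;kP)\to H^2(\bo X;kP)\to H^3(X,\bo X;kP)$$
sends $[\omega]$ to $nc$. This composite is zero and $c\ne0$, so $n$ is even.
\end{proof}

\subsection{A minimal wall}

We use Dunwoody's tracks \cite{Du}. Suppose that an equivariant map from $\bo\wt X$ to a $P$-tree sends some strips across edges, and the rest to vertices. Extend it equivariantly to $Y$ in the standard way. The components of the preimage of the midpoints of edges are disjoint two-sided tracks. Each track $\tau$ separates $Y$ into two components, and its stabilizer $K$ acts cocompactly on it. In particular $K$ is finitely generated.

Suppose that $\tau$ contains a line. The two components of $Y\setminus\tau$ meet $\Omega$ in complementary $K$-cuts, whose trace is the set of lines in $\tau$. These cuts are nested with their translates. They are also \emph{coarsely connected}: for some $r_0$, any two points of the cut are joined within it by a chain with steps of length at most $r_0$. Indeed, every point of $\tau$ is at bounded distance from a line of $\tau$, so each cut is coarsely dense in its component.

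Apply this to $R_0$. Let $\tau_1$ be the track containing $\ell_0$, with stabilizer $C_1$ and set of lines $\Lambda_1$. The pair $(C_1,\Lambda_1)$ is admissible.

\begin{dfn}[Wall]
A \emph{wall} is a set $z\inc\Lambda_1$ containing $\ell_0$, which is the trace of a $C_1$-cut $A$ such that:
\begin{itemize}
\item $A$ contains the positive side of every line of $z$;
\item for all $g\in P$, the sets $z$ and $gz$ are disjoint or equal, and $A$ and $gA$ are nested.
\end{itemize}
\end{dfn}

For instance $\Lambda_1$ is a wall. Let $z_n$ be a decreasing sequence of walls, with intersection $z_\infty$. Being a cycle is a local condition, so $z_\infty$ is a cycle. The cocycles $\beta_{z_n}$ converge to $\beta_{z_\infty}$ edge by edge, so the corresponding cuts converge pointwise. Both conditions in the definition pass to the limit, and $z_\infty$ is a wall. As $\Lambda_1$ is countable, Zorn's lemma gives a wall which is minimal for inclusion.

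\emph{From now on $z$ is a minimal wall, $A$ is its cut, and $C$ is the stabilizer of $z$ in $P$.}

An element of $C$ preserves $\tau_1$, so lies in $C_1$. It preserves $A$ by Lemma \ref{empty} and positivity. Let $\calh$ be the family of translates of $A$ and $A^c$. By Lemma \ref{cycles}, if $gA$ separates two points at distance $r$, then some line of $gz$ passes within $r+r_1$ of them. Distinct translates of $z$ are disjoint. Hence
\begin{equation}\label{bound}
\begin{gathered}
\text{the number of members of $\calh$ separating two points}\\
\text{is bounded in terms of their distance.}
\end{gathered}
\end{equation}
By (T4) we obtain the tree $R$ and the map $\bo\wt X\to R$ of Proposition \ref{essential}.

\begin{lem}\label{nontriv}
The group $P$ has no fixed point in $R$.
\end{lem}

\begin{proof}
Otherwise all edges of $R$ contain the fixed vertex, since they form one orbit. So one of $A,A^c$, call it $h$, is disjoint from $gh$ for all $g\notin C$. Cut $\Pi_{b_0}$ along the lines of $z$, and let $\Theta$ be the region adjacent to $\ell_0$ whose vertices lie in $h$. This region contradicts (b).
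\end{proof}

Now apply the construction of tracks to $R$. The lines of the track through $\ell_0$ form a wall contained in $z$, hence equal to $z$. It follows that \emph{$(C,z)$ is admissible, and all members of $\calh$ are coarsely connected}, with the same constant $r_0$. By Lemma \ref{cycles}, $z$ is a cycle for $(C,z)$.

\begin{lem}\label{circuit}
The only cycles for $(C,z)$ are $\emptyset$ and $z$.
\end{lem}

\begin{proof}
For $h\in\calh$, let $z_h$ be its trace and $C_h$ its stabilizer, a conjugate of $C$. A \emph{part} of $h$ is a $C_h$-cut $D\inc h$ whose trace is contained in $z_h$. This trace consists of the lines of $z_h$ having a side in $D$. By Lemma \ref{empty}, it is $\emptyset$ or $z_h$ only if $D$ is $\emptyset$ or $h$. The other parts are \emph{proper}. We shall twice use the following observation, which is immediate from the definition of frontiers:
\begin{itemize}
\item[($*$)] if $D'$ is a $K$-cut, and $D$ is a cut (for any group) each of whose $r$-frontiers lies at bounded distance from $D'^c$, then $D\cap D'$ is a $K$-cut.
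\end{itemize}

Suppose that there is a cycle other than $\emptyset$ and $z$. It is the trace of a $C$-cut by Lemma \ref{cycles}. The intersections of this cut with $A$ and $A^c$ are parts, and one of them is proper. So some $h\in\calh$ has a proper part $D$.

\emph{Step 1: we may assume that $D$ contains or misses each member $h'\subsetneq h$ of $\calh$.}

For such an $h'$, both sides of every line of $z_h$ lie outside $h'$. The frontiers of $D$ are at bounded distance from these lines. By ($*$), the set $D\cap h'$ is a part of $h'$.

If this part is proper, then $h'$ meets the $r_0$-frontier of $D$, by coarse connectedness. So $h'$ contains a point at bounded distance from $h^c$, with a bound independent of $h'$. By \eqref{bound}, chains of such $h'$ have bounded length. Take $h'\inc h$ minimal with $D\cap h'$ proper, and replace $(h,D)$ by $(h',D\cap h')$. After a translation we may also assume $z_h=z$.

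\emph{Step 2: a smaller cut.}

Let $\cald$ be the set of parts of $h$ which contain or miss each $h'\subsetneq h$. It is a $C$-invariant Boolean algebra of subsets of $h$, and it contains a proper part. It is closed under arbitrary intersections. Indeed, the $r$-frontier of an intersection lies in the union of the $r$-frontiers, and these are uniformly controlled by Lemma \ref{cycles}.

Let $E$ be the smallest member of $\cald$ containing a side of $\ell_0$. It is an atom of $\cald$, and its trace $z'$ satisfies $\ell_0\in z'\subsetneq z$. One of $E,E^c$ contains the positive side of every line of $z'$. We show that $z'$ is a wall, contradicting minimality.

\emph{Step 3: $E$ is nested with its translates.}

If $g\in C$, then $E$ and $gE$ are atoms of $\cald$. They are equal or disjoint, and so are their traces.

If $g\notin C$, then $z$ and $gz$ are disjoint, and so are $z'$ and $gz'$. Choose disjoint sets $h_1\in\{h,h^c\}$ and $h_2\in\{gh,gh^c\}$. Either $h_2$ is disjoint from $h$, or $h_2\subsetneq h$. In both cases $E$ contains or misses $h_2$. Similarly $gE$ contains or misses $h_1$. Let $E_1\in\{E,E^c\}$ miss $h_2$, and let $E_2\in\{gE,gE^c\}$ miss $h_1$.

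The frontiers of $E_2$ are at bounded distance from the lines of $gz$, hence from $h_2\inc E_1^c$. By ($*$), the set $E_1\cap E_2$ is a $C$-cut. A line of $z$ has one side in $h_1$ and is not in the trace of $E_2$, so $E_2$ misses both its sides. In the same way $E_1$ misses both sides of every line of $gz$. Thus $E_1\cap E_2$ has empty trace, and it is empty by Lemma \ref{empty}.
\end{proof}

\subsection{The wall is a surface}

\begin{proof}[Proof of Proposition \ref{essential}]
It remains to construct $F$. Choose the basis of $C$ which minimizes the sum, over the $C$-orbits in $z$, of the translation lengths in $\Gamma$ of the generators of line stabilizers. The Whitehead graph $W_x$ of a vertex $x\in\Gamma$ has one vertex for each edge of $\Gamma$ at $x$. It has one edge for each $\ell\in z$ with $x\in\alpha(\ell)$, joining the two edges of $\alpha(\ell)$ at $x$.

The graph $W_x$ is connected. This is clear if $C$ is cyclic. Otherwise, if it were disconnected, $\Gamma$ would be the union of two infinite subtrees meeting at $x$, with each $\alpha(\ell)$ contained in one of them. Both would contain axes, since every half-tree contains a translate of any given axis. So $z$ would be the disjoint union of two non-empty cycles, contradicting Lemma \ref{circuit}.

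By Whitehead's lemma (see \cite{St}), if a Whitehead graph is connected and has a cut vertex, then a change of basis reduces the total length. So $W_x$ has no cut vertex.

All valences in $W_x$ are even, so it contains an embedded circle. We extend this circle to a cycle $z'\inc z$ which contains no other line whose axis passes through $x$. Suppose that we have decided which of the lines with axis meeting a finite subtree $S\ni x$ belong to $z'$, so that every edge with an endpoint in $S$ is covered an even number of times. Let $y\notin S$ be joined to $S$ by an edge $a$. The lines already considered give exactly the edges of $W_y$ at $a$, and an even number of these have been chosen. As $W_y\setminus\{a\}$ is connected, we can choose further edges in it so that all valences in $W_y$ become even. We add $y$ to $S$ and continue, exhausting $\Gamma$.

By Lemma \ref{circuit}, $z'=z$. So $W_x$ is a circle. Glue a band $\ell\times[0,1]$ to $\Gamma$ along $\alpha(\ell)$, equivariantly, for each $\ell\in z$. Every vertex of $\Gamma$ has a circle as its link, so the result is a simply connected surface $\wt F$ whose boundary components are the lines of $z$. The group $C$ acts on it freely and cocompactly.
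\end{proof}

\section{From a surface to a $3$-manifold}\label{mfd}

We keep the notation of Section \ref{surf}, and now also assume that $U$ is maximal.

\begin{prop}\label{piece}
There are a compact aspherical $3$-manifold $M_v$ with $\pi_1$-injective boundary and fundamental group $P$, and an equivariant map $j$ from $\calb$ to the set of boundary planes of $\wt M_v$, such that $b_0$ is the only preimage of $j(b_0)$. If $G_{b_0}$ has finite index in $P$, then $j$ is injective.
\end{prop}

\subsection{Thickening}

Glue $F\times[-1,1]$ to $\bo X\times[0,1]$, identifying $\bo F\times[-1,1]$ with the images in $\bo X\times\{1\}$ of the strips of the lines of $z$, with positive sides at $+1$. This gives a compact $3$-manifold $N$, possibly disconnected. It is the quotient by $P$ of
$$\wh N=(\bo\wt X\times[0,1])\ \cup\ \bigl(P\times_C(\wt F\times[-1,1])\bigr).$$
We write $\bo N=\bo X\sqcup L$ and $\bo\wh N=\bo\wt X\sqcup\wh L$, identifying $\bo X$ with $\bo X\times\{0\}$.

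The map to $R$ extends to $\wh N$. It sends each copy of $\wt F\times[-1,1]$ across an edge, and $\wh L$ to vertices. For a vertex $w$ of $R$, let $\wh L_w$ be the part of $\wh L$ over $w$. The stabilizer $P_w$ is finitely generated, because $P$ and $C$ are. Embed $\wh L_w$ equivariantly in a contractible free $P_w$-complex $E_w$ with cocompact $1$-skeleton. Attach these complexes to $\wh N$ equivariantly.

The result $\wt Z$ has the homotopy type of a tree of contractible spaces over $R$, so it is contractible. Its quotient is $Z=N\cup_LW$, where $W$ is the quotient of $\bigsqcup_w E_w$. The pair $(Z,\bo X)$ has the same cohomology as $(X,\bo X)$.

\begin{lem}\label{van}
One has $H^i(W,L;kP)=0$ for $i\le2$.
\end{lem}

\begin{proof}
By excision and duality, $H^i(N,\bo X;kP)=H^i(F,\bo F;kP)=H_{2-i}(F;kP)$. This vanishes for $i\le1$, because $\pi_1(F)$ embeds in $P$ and $\wt F$ is contractible. The exact sequence of the triple $(Z,N,\bo X)$ and Proposition \ref{vertex} give $H^i(Z,N;kP)=0$ for $i\le2$. We conclude by excision.
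\end{proof}

\begin{lem}\label{planar}
Every component $\Sigma$ of $\wh L$ is planar.
\end{lem}

\begin{proof}
If not, there are two classes in $H^1_c(\Sigma;k)$ whose product is the class of a triangle $\sigma\inc\Sigma$. Extend them by zero to classes in $H^1_c(\wh L;k)=H^1(L;kP)$. By Lemma \ref{van} they extend to $W$. Their cup product, formed with pointwise multiplication on $kP$, extends too. So the class of $\sigma$ has trivial image under
$$H^2(L;kP)\to H^3(W,L;kP)=H^3(Z,N;kP)\to H^3(Z,\bo X;kP).$$

On the other hand, triangulate $N$. Adding the coboundary of $\sigma$ in $\wt Z$ shows that this image is represented by the tetrahedron of $\wh N$ adjacent to $\sigma$. Any two tetrahedra in a component of $\wh N$ are cohomologous. Every component contains a plane $\Pi_b$, and a tetrahedron adjacent to $\Pi_b$ represents $\bar c_b\neq0$. This is a contradiction.
\end{proof}

\subsection{Compressing}

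The next lemma is a special case of Maskit's planarity theorem \cite{Ms}. We recall the usual argument, which does not require $S$ to be orientable.

\begin{lem}\label{maskit}
Let $\Sigma$ be a planar regular covering of a closed connected surface $S$, with torsion-free deck group. There is a finite family of disjoint two-sided simple curves in $S$, lifting to circles in $\Sigma$, such that surgery on all these circles leaves only simply connected components.
\end{lem}

\begin{proof}
Give $S$ a metric of constant curvature. If $\Sigma$ is not simply connected, let $u$ be a shortest essential loop in $\Sigma$. It is a simple closed geodesic. Suppose that it meets a different translate. By planarity they meet in at least two points, which cut the two circles into four arcs. The shortest arc, together with either arc of the other circle, forms a loop with corners which is no longer than $u$. One of these two loops is essential, a contradiction.

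So the translates of $u$ are disjoint or equal. The stabilizer of $u$ is finite, hence trivial, and $u$ projects to an essential two-sided simple curve. Surgery preserves planarity and replaces $S$ by one or two surfaces, each of greater Euler characteristic. We conclude by induction.
\end{proof}

Fix a vertex $w$ of $R$, and write $V=P_w$. By Lemmas \ref{planar} and \ref{maskit}, there is a $V$-invariant family $\calu$ of disjoint circles in $\wh L_w$, such that surgery gives a surface $\wh L'_w$ with simply connected components. The action of $V$ on $\calu$ is free, with finitely many orbits. We take no circle in components which are already simply connected. To make room for the corresponding $2$-handles, we have to split $V$ along these circles.

\begin{lem}\label{discs}
There is a $V$-tree $T_w$ with edge set $\calu$, and an equivariant map $\wh L_w\to T_w$ which sends an annulus around each $u\in\calu$ across the edge $u$, and the rest to vertices.
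\end{lem}

\begin{proof}
Triangulate the annuli as we did for the strips, and let $u^*$ be the set of edges crossing $u$. Lemma \ref{van} holds for the pair $(E_w/V,\wh L_w/V)$ with coefficients in $kV$, a direct summand of $kP$. By the vanishing of $H^2$, the cocycle $u^*$ extends to a finitely supported cocycle on $E_w$. This is the coboundary of a set of vertices $D_u$. We choose these sets equivariantly, so any two vertices are separated by finitely many of them.

Let $u\ne u'$. Passing to complements, we may assume that $D_u$ misses both sides of $u'$, and $D_{u'}$ misses both sides of $u$. The coboundary of $D_u\cap D_{u'}$ is then finite and contains no edge of $\wh L_w$. By the vanishing of $H^1$, this set is constant on $\wh L_w$, so it is disjoint from $\wh L_w$. Thus the sets $D_u\cap\wh L_w$ are nested, and (T4) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{piece}]
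Attach $2$-handles to a collar of $\wh L_w$ along $\calu$. The new boundary is $\wh L'_w$, and each of its components lies over a vertex $t$ of $T_w$. For each $t$, map the components over $t$ equivariantly to a contractible free $V_t$-complex, and attach the mapping cylinder $E'_t$.

The union of the collar, the handles and the $E'_t$ is homotopy equivalent to the union of the $E'_t$ and the co-cores of the handles. The co-cores correspond bijectively to the edges of $T_w$, so this union is contractible. We use it in place of $E_w$, equivariantly for all $w$.

After this change, $\wt Z$ is a contractible free $P$-space which is the union of a cocompact $3$-manifold $\wh N'$ and the spaces $E'_t$. They meet along a bicollared surface $\wh L'$ whose components are planes or spheres. By van Kampen's theorem, the components of $\wh N'$ are simply connected. Let $U'$ be the $P$-tree dual to $\wh L'$. Its edge stabilizers are closed surface groups or trivial. Each $G_b$ with $b\in\calb$ is elliptic in it, since it preserves the component of $\wh N'$ containing $\Pi_b$.

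By (T2) and maximality of $U$, the group $P$ fixes a vertex of $U'$. Now $P$ is not elliptic in $R$, while the stabilizers of the spaces $E'_t$ are. So is the stabilizer of a component of $\wh N'$ containing no copy of $\wt F$, since such a component is a product $\Pi_b\times[0,1]$ lying over a vertex of $R$. Therefore $P$ preserves a component $\wh N_0$ containing a copy of $\wt F$. It then contains all of them, and every plane which contains a line of $Pz$.

Let $M_v$ be $\wh N_0/P$, with boundary spheres capped off by balls. Then $\pi_1(M_v)=P$, and the boundary of $\wt M_v$ consists of planes. Since $P$ is one-ended and these planes are not compact,
$$\pi_2(M_v)=H_2(\wt M_v;\Z)=H^1_c(\wt M_v,\bo\wt M_v;\Z)=0 .$$
As $\wt M_v$ is not compact, it is contractible.

If $\Pi_b\inc\wh N_0$, let $j(b)=\Pi_b$. Otherwise, let $j(b)$ be the component of $\wh L'$ giving the first edge of the path in $U'$ from $\wh N_0$ to the component containing $\Pi_b$. It is $G_b$-invariant, so it is a plane. In the first case $b$ is the only preimage of $j(b)$, and this applies to $b_0$.

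If $G_{b_0}$ has finite index in $P$, then so does every closed surface subgroup of $P$. No $G_b$ is then elliptic in $R$, so the first case always occurs and $j$ is injective.
\end{proof}

\subsection{The other incident edges}

The manifold $M_v$ was built from one edge $b_0$, but it works for all of them. Note that $G_b$ always has finite index in the stabilizer of $j(b)$, since both are closed surface groups.

\begin{lem}\label{all}
The map $j$ is onto. If $G_b$ is not universally elliptic, then $b$ is the only preimage of $j(b)$.
\end{lem}

\begin{proof}
Suppose that $G_b$ is not universally elliptic, and $j(b)=j(b')$ with $b'\ne b$. Then $G_b$ and $G_{b'}$ are commensurable. Let $(M',j')$ be given by Proposition \ref{piece} applied to $b$. The planes $j'(b)$ and $j'(b')$ are distinct. So $\wt M'/(G_b\cap G_{b'})$ has two closed boundary components whose inclusions are homotopy equivalences. They are homologous mod $2$, which forces this manifold to be compact. Thus $G_b$ has finite index in $P$. So does $G_{b_0}$, and $j$ is injective, a contradiction.

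By duality, restriction to the boundary identifies $H^2(P;kP)=H^2_c(\wt M_v;k)$ with the set of sums of an even number of boundary planes. If $j$ missed two planes, their sum would restrict to zero in $H^2(\bo X;kP)$, contradicting Proposition \ref{vertex}. If $j$ missed exactly one plane, this plane would be invariant and $P$ would be a closed surface group. Then $j$ would be injective, and $\wt M_v$ would have two boundary planes because $H^2(P;kP)=k$. So $v$ would have valence one, which is impossible in a minimal tree.
\end{proof}

\section{Flexible vertices}\label{flex}

\subsection{The description}

\begin{thm}\label{main}
Let $G$ be torsion-free, finitely presented, and $1$-acyclic at infinity. Let $Q=G_q$ be a flexible vertex stabilizer of a JSJ tree $T_J$ over surface groups. Then $Q$ is a hanging $3$-manifold group.
\end{thm}

\begin{proof}
Take a surface tree in which $Q$ is not elliptic. By (T1) and Lemma \ref{max}, some maximal tree dominates both this tree and $T_J$. Applying (T1) again, we get a maximal tree $U$ which refines $T_J$. The preimage $U_Q$ of $q$ is not a point, and $Q$ acts minimally on it.

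No edge $b$ of $U_Q$ has a universally elliptic stabilizer. Otherwise, collapsing all edges of $U$ outside $Gb$ would give a tree with universally elliptic edge stabilizers in which $Q$ is not elliptic, and $T_J$ would not dominate it.

Proposition \ref{piece} and Lemma \ref{all} thus apply at every vertex $v$ of $U_Q$. We choose the manifolds $\wt M_v$ and the maps $j_v$ equivariantly. For an edge $b=vv'$ of $U_Q$, the planes $j_v(b)$ and $j_{v'}(b)$ have $b$ as their only preimage, so both have stabilizer $G_b$. An isomorphism between closed surface groups is induced by a homeomorphism. We may therefore glue these two planes by a $G_b$-equivariant homeomorphism.

Doing so $Q$-equivariantly gives a contractible $3$-manifold $\wt M$ with a free cocompact action of $Q$. Let $M=\wt M/Q$. By Lemma \ref{all}, the boundary of $\wt M$ consists exactly of the planes $j_v(b)$, where $b$ is an edge of $U$ meeting $U_Q$ only at $v$. These edges correspond to the edges of $T_J$ at $q$, with the same stabilizers, and $G_b$ has finite index in the stabilizer of $j_v(b)$.
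\end{proof}

\begin{cor}\label{dual}
Let $Q=\pi_1(M)$ be as above. The action of $Q$ on any surface tree is dominated by the tree dual to a finite family of disjoint closed two-sided $\pi_1$-injective surfaces in the interior of $M$. Conversely, every such family defines a surface tree refining $T_J$.
\end{cor}

\begin{proof}
Boundary subgroups contain edge stabilizers of $T_J$ with finite index, so they are universally elliptic. Given a surface tree, there is thus an equivariant map from $\wt M$ to it which sends boundary planes to vertices. The standard transversality argument, followed by compressions given by the loop theorem (see \cite[Chapter 6]{He}), produces the family of surfaces. The converse follows from (T2).
\end{proof}

\subsection{Recognizing $3$-manifold groups}

\begin{cor}\label{recog}
Let $G$ be as in Theorem \ref{main}. Suppose that $G$ splits over a surface group, but not over a universally elliptic one. Then $G$ is the fundamental group of a closed aspherical $3$-manifold. This applies in particular if there are two surface trees such that every subgroup elliptic in both is free.
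\end{cor}

\begin{proof}
The JSJ tree is a point, and $G$ is flexible. As there is no incident edge, $M$ has empty boundary.

Given two trees as in the last assertion, one of them is non-trivial because $G$ is not free. Every universally elliptic subgroup is free, and $G$ does not split over a free group by Corollary \ref{closed}.
\end{proof}

\begin{example}\label{fib}
By Agol's theorem \cite{Ag}, a closed hyperbolic $3$-manifold has a finite cover which fibers over the circle and has first Betti number at least $2$. Fibered classes form an open set, so this cover has two fibrations with non-proportional classes. They define two splittings, and the intersection of the two fiber groups is free. So every closed hyperbolic $3$-manifold has a finite cover which occurs in Theorem \ref{main}.
\end{example}

\begin{example}\label{FF}
One-endedness alone is not enough. Consider the product of two free groups of rank $2$. It acts on the Cayley tree of each factor with free edge stabilizers, and only the trivial subgroup is elliptic in both trees. As the product is one-ended, its JSJ tree over surface groups is a flexible point. It contains finitely generated subgroups which are not finitely presented, so it is not a $3$-manifold group by Scott's theorem \cite{Sc}.
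\end{example}

\end{document}
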